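\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\Qres}{Q_{\mathrm{res}}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\sm}{\setminus}

\title{Dirac's theorem for graphs without short cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Dirac's theorem to graphs of given girth. For every $k$ and all large $d$, we show that a graph with girth at least $2k+1$, minimum degree at least $d$ and at most $2\sum_{i=0}^k(d-1)^i$ vertices has a Hamilton cycle. For $k=2$ it is enough to forbid $C_4$. The case $k=1$ is Dirac's theorem, and for $k\in\{2,3,5\}$ there are infinitely many orders at which the minimum degree cannot be lowered even by one. We deduce this from a Hamiltonicity criterion which uses only upper bounds on the densities of subgraphs.
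\end{abstract}
\maketitle

\section{Introduction}

Dirac~\cite{Dirac} proved in 1952 that a graph with minimum degree $d\ge2$ and at most $2d$ vertices is Hamiltonian. Such a graph is full of short cycles. If short cycles are forbidden, then the same minimum degree forces many more vertices, and it should force a correspondingly longer cycle. Ore~\cite{Ore} took up this problem in 1967, and his bounds were improved by Voss~\cite{Voss} and by Ellingham and Menser~\cite{EM}, among others. Sudakov and Verstra\"ete~\cite{SV} showed that minimum degree $d$ and girth at least $2k+1$ force a cycle of length $\Omega(d^k)$. These results lose at least a constant factor against the number of vertices, so they do not give Hamilton cycles.

In sparse graphs, Hamiltonicity is mostly known under an assumption of randomness or expansion. Lee and Sudakov~\cite{LS} proved a version of Dirac's theorem for subgraphs of random graphs. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} showed that all sufficiently strong expanders are Hamiltonian. Recently Brada\v{c} and Janzer~\cite{BJ} showed that much weaker expansion suffices for regular graphs of at least polylogarithmic degree which are either bipartite or far from bipartite.

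\medskip

A different line of work transfers theorems about dense graphs to graphs which are nearly as dense as a forbidden subgraph allows, with no assumption of randomness. For example, Conlon, Fox, Sudakov and Zhao~\cite{CFSZ} proved removal lemmas for $C_4$-free graphs; see Conlon's survey~\cite{Conlon}. We prove Dirac's theorem in this setting. Write
\[M_k(x)=1+(x-1)+(x-1)^2+\dots+(x-1)^k\,.\]

\begin{theorem}\label{thm:girth}
For every $k\ge2$ there is $d_0$ such that the following holds for all integers $d\ge d_0$. Every graph with girth at least $2k+1$, minimum degree at least $d$ and at most $2M_k(d)$ vertices is Hamiltonian.
\end{theorem}

Since $M_1(d)=d$, the same statement for $k=1$ is Dirac's theorem. For $k=2$ we can allow triangles.

\begin{theorem}\label{thm:C4}
For all sufficiently large integers $d$, every $C_4$-free graph with minimum degree at least $d$ and at most $2(d^2-d+1)$ vertices is Hamiltonian.
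\end{theorem}

To see that the degree condition is sharp, let $k\in\{2,3,5\}$ and let $q$ be a prime power. The incidence graph of a generalised $(k+1)$-gon of order $q$ is bipartite and $(q+1)$-regular, with girth $2k+2$ and $2M_k(q+1)$ vertices (it comes from a projective plane if $k=2$; see~\cite{Benson} for the other cases). Deleting one vertex leaves a non-Hamiltonian graph of minimum degree $q$. So for large $q$ and $n=2M_k(q+1)-1$, the least minimum degree which forces a Hamilton cycle is exactly $q+1$. For other values of $k$ we make no claim of sharpness, since it is not known whether graphs as dense as those in Theorem~\ref{thm:girth} exist. The Petersen graph shows that some lower bound on $d$ is needed.

To the best of our knowledge, neither theorem was known even in an asymptotic form. The results of~\cite{BJ,DMMPS} do not cover these graphs, since the hypotheses do not exclude graphs which are irregular, nearly disconnected or nearly bipartite.

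Apart from a check of $2$-connectivity, our proof uses the absence of short cycles only to bound the densities of subgraphs. For vertex sets $S$ and $T$, let $e(S,T)$ be the number of pairs $(u,v)\in S\times T$ such that $uv$ is an edge. Given positive reals $d$, $M$ and $\alpha$, we call a graph \emph{$(d,M,\alpha)$-sparse} if
\begin{equation}\label{eq:sparse}
e(S,T)\le ds\,(s/M)^\alpha
\end{equation}
whenever $S$ and $T$ have the same size $s\le M$ and are either equal or disjoint.

\begin{theorem}\label{thm:main}
For all $\alpha,\eps>0$ there is $n_0$ with the following property. Let $G$ be a $2$-connected $(d,M,\alpha)$-sparse graph on $n\ge n_0$ vertices. Suppose that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ has minimum degree at least $d$ and $n\le 2M$, or
\item $G$ is $d$-regular and $n\le(3-\eps)M$.
\end{enumerate}
Then $G$ is Hamiltonian.
\end{theorem}

Every graph is $(d,d,1)$-sparse. Thus (a) contains Dirac's theorem for large graphs, and (b) contains the asymptotic form of Jackson's theorem~\cite{Jackson} that $2$-connected $d$-regular graphs on at most $3d$ vertices are Hamiltonian. We record two further consequences.

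\begin{corollary}\label{cor:F}
Let $c,\beta,\eps>0$ and let $\mathcal F$ be a family of graphs. Suppose that $\mathcal F$-free graphs on $s$ vertices, and $\mathcal F$-free bipartite graphs with both classes of size $s$, have average degree at most $(c+o(1))s^\beta$. Then for large $n$, every $\mathcal F$-free graph on $n$ vertices with minimum degree at least $(c+\eps)(n/2)^\beta$ is Hamiltonian.
\end{corollary}

For $K_{2,t}$ we may take $c=\sqrt{t-1}$ and $\beta=1/2$, and for $K_{3,3}$ we may take $c=1$ and $\beta=2/3$; see~\cite{Fur1,Fur2}. In both cases the resulting condition is asymptotically sharp, as one sees from two disjoint copies of the graphs of F\"uredi~\cite{Fur1} and Brown~\cite{Brown} respectively.

\begin{corollary}\label{cor:regular}
Given $k\ge2$ and $\eps>0$, if $d$ is large then every $2$-connected $d$-regular graph with girth at least $2k+1$ and at most $(3-\eps)d^k$ vertices is Hamiltonian.
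\end{corollary}

For instance, recall that a \emph{cage} is a smallest regular graph of given degree and girth. Cages are $2$-connected, and their order increases with the girth~\cite{FHR}. By deleting perfect matchings from the incidence graphs above, we see that for $k\in\{3,5\}$ a cage of degree $d$ and girth $2k+1$ has at most $(2+o(1))d^k$ vertices. Hence all cages of girth $7$ or $11$ and large degree are Hamiltonian.

We do not know whether $d_0$ in Theorem~\ref{thm:girth} can be chosen independently of $k$. It would also be interesting to decide whether every $2$-connected $n$-vertex graph with girth at least $2k+1$ and large minimum degree $d$ has a cycle of length at least $\min\{n,2M_k(d)\}$, as Dirac proved for $k=1$.

\subsection{Ideas of the proof, and plan of the paper}

A dense graph which satisfies Dirac's condition is a robust expander, or is nearly disconnected, or has a nearly independent set containing half of its vertices; see K\"uhn, Lapinskas and Osthus~\cite{KLO}, and see~\cite{KLOS} for the corresponding structure of regular graphs. We show that~\eqref{eq:sparse} is enough to give the same three cases. We reduce each of them to finding a Hamilton cycle in an auxiliary digraph. Lemma~\ref{lem:ham}, a sparse analogue of a theorem of K\"uhn, Osthus and Treglown~\cite{KOT}, provides this cycle.

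We prove Lemma~\ref{lem:ham} by the reservoir method of Allen, B\"ottcher, Kohayakawa and Person~\cite{ABKP}, a form of the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. We build a path from which any part of a random set $R$ can be released. As in the work of Allen, Parczyk and Pfenninger~\cite{APP}, a fractional matching then tells us how to cover the other vertices. In our case it gives a small number of paths, which we join through $R$.

The exact bound on $n$ matters in the third case, where we must find a bipartition whose larger class contains enough disjoint edges to make up the difference in size. In a dense graph one can move exceptional vertices between the classes freely. Here a few such moves may remove the whole neighbourhood of another vertex. We therefore order the exceptional vertices by degeneracy, and pass between two extreme partitions by single moves which keep all degrees across the partition large.

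Section~\ref{sec:tools} collects our tools. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce the other results in Section~\ref{sec:apps}. The proofs of the Connecting Lemma and the Reservoir Lemma are in Sections~\ref{sec:connect} and~\ref{sec:reservoir}.

\section{Tools}\label{sec:tools}

\subsection{Notation}

Digraphs may have loops and pairs of opposite edges, but no parallel edges. In a digraph, $e(S,T)$ counts the edges from $S$ to $T$, and paths and cycles are directed. A single vertex counts as a path.

Let $P$ be a matrix whose rows and columns are indexed by vertices. We write $P[S,T]$ for the submatrix with rows $S$ and columns $T$, and $P(S,T)$ for the sum of its entries. A digraph \emph{supports} $P$ if $uv$ is an edge whenever $P(u,v)\neq0$. We write $\J$ for an all-ones matrix, and $\|\cdot\|$ for the Euclidean norm of a vector or the operator norm of a matrix. An event holds \emph{a.a.s.}\ if its probability tends to $1$ with the number of vertices.

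\subsection{Standard results}

We use Chernoff's inequality and its matrix version, for which see Tropp~\cite{Tropp}.

\begin{theorem}\label{thm:chernoff}
Let $0<\delta\le1$. If $X$ is a sum of independent random variables with values in $[0,w]$, and $\mathbb EX=\mu$, then
\[\Pr\big(|X-\mu|\ge\delta\mu\big)\le2e^{-\delta^2\mu/(3w)}\,.\]
If $X$ is a sum of independent random positive semidefinite matrices of order at most $m$ and norm at most $w$, and $\|\mathbb EX\|\le\mu$, then
\[\Pr\big(\|X\|\ge(1+\delta)\mu\big)\le me^{-\delta^2\mu/(3w)}\,.\]
\end{theorem}

We also need Cheeger's inequality, Haxell's matching condition, and the Moore bound for irregular graphs.

\begin{theorem}[Sinclair and Jerrum~\cite{SJ}]\label{thm:cheeger}
Let $A$ be a symmetric stochastic matrix indexed by $\Omega$. If $A(\Sigma,\Omega\sm\Sigma)\ge\phi|\Sigma|$ for all $\Sigma\subseteq\Omega$ with $|\Sigma|\le|\Omega|/2$, where $\phi>0$, then the second largest eigenvalue of $A$ is at most $1-\phi^2/2$.
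\end{theorem}

\begin{theorem}[Haxell~\cite{Haxell}]\label{thm:haxell}
Let $\mathcal H_1,\dots,\mathcal H_q$ be families of $t$-element subsets of a set $R$. Suppose that for every nonempty $I\subseteq[q]$ and every $Z\subseteq R$ with $|Z|\le(2t-1)(|I|-1)$, some member of $\bigcup_{i\in I}\mathcal H_i$ is disjoint from $Z$. Then one can choose pairwise disjoint sets, one from each $\mathcal H_i$.
\end{theorem}

\begin{theorem}[Alon, Hoory and Linial~\cite{AHL}]\label{thm:moore}
A graph with average degree $x\ge2$ and girth at least $2k+1$ has at least $1+x\sum_{i=0}^{k-1}(x-1)^i\ge M_k(x)$ vertices. If its girth is at least $2k+2$, then it has at least $2M_k(x)$ vertices.
\end{theorem}

\subsection{Sparse expanders}

Throughout this section we assume $0<\alpha\le1\le K$.

\begin{definition}[Expander]
A digraph on a set $V$ of $m$ vertices is an \emph{$(\alpha,K,\tau,\nu)$-expander} if there is a real $d>0$ such that
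\begin{enumerate}[label=\textup{(E\arabic*)}]
\item\label{E1} all indegrees and outdegrees are at least $d$,
\item\label{E2} $e(S,T)\le Kds(s/m)^\alpha$ whenever $|S|,|T|\le s$, and
\item\label{E3} $e(X,Y)\ge\nu dm$ whenever $|X|,|Y|\ge\tau m$ and $|X|+|Y|\ge(1-\nu)m$.
\end{enumerate}
\end{definition}

Applying~\ref{E2} to a single edge gives $d\ge m^\alpha/K$. For nonempty $S$, by splitting $V$ into at most $2m/|S|$ sets of size at most $|S|$, we also obtain
\begin{equation}\label{eq:touch}
e(S,V),\ e(V,S)\le 2Kdm\,(|S|/m)^\alpha\,.
\end{equation}

\begin{lemma}\label{lem:ham}
Given $\alpha,K,\tau,\nu>0$ with $8K(4\tau)^\alpha\le1$, every $(\alpha,K,\tau,\nu)$-expander with sufficiently many vertices has a Hamilton cycle.
\end{lemma}

We prove this at the end of the section.

\subsection{Fractional matchings}

We call a doubly stochastic $m\times m$ matrix $P$ \emph{$(\alpha,C,\gamma)$-mixing} if
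\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} $P(S,T)\le Cs(s/m)^\alpha$ whenever $|S|,|T|\le s$, and
\item\label{P2} $\|P-\J/m\|\le1-\gamma$.
\end{enumerate}
The entries of such a matrix are at most $Cm^{-\alpha}$, and its transpose is also mixing.

\begin{lemma}\label{lem:weights}
Given $\alpha,K,\tau,\nu>0$ with $4K(2\tau)^\alpha\le1$, there are $C,\gamma>0$ such that every $(\alpha,K,\tau,\nu)$-expander supports an $(\alpha,C,\gamma)$-mixing matrix.
\end{lemma}

\begin{proof}
We may assume $\nu\le1/2$. Set $C=2K/\nu$, choose $\sigma>0$ with $C\sigma^\alpha\le1/2$, and set $\theta=\min\{\nu,\sigma/2\}$. Choose $L\ge K$ with $4K(K/L)^\alpha\le\theta/2$. Let $D$ be an expander as in the statement. By~\ref{E1} and~\ref{E2},
\begin{equation}\label{eq:small}
e(X,V\sm Z),\ e(V\sm Z,X)\ge d|X|/2\qquad\text{if $|X|\le\tau m$ and $|Z|\le2|X|$.}
\end{equation}

As $D$ has at most $Kdm$ edges, at most $Km/L$ vertices have outdegree greater than $Ld$, and at most $Km/L$ have indegree greater than $Ld$. Delete the edges leaving the former and the edges entering the latter. By~\eqref{eq:touch}, we delete at most $\theta dm/2$ edges. Let $P'$ have entry $\nu/(Ld)$ on each remaining edge and $0$ elsewhere. Put $a(v)=1-P'(v,V)$ and $b(v)=1-P'(V,v)$. These numbers lie in $[1-\nu,1]$, and their sums $a(V)$ and $b(V)$ are equal.

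We look for a nonnegative matrix $P''$ supported by $D$, with row sums $a$, column sums $b$, and entries at most $1/(\nu d)$. By the max-flow min-cut theorem, it exists provided that
\begin{equation}\label{eq:cut}
\frac{e(X,Y)}{\nu d}\ge a(X)-b(V\sm Y)=b(Y)-a(V\sm X)
\end{equation}
for all $X,Y\subseteq V$. The right-hand side is at most $\min\{|X|,|Y|\}$, and we may assume it is positive. Then $(1-\nu)|V\sm Y|<|X|$ and $(1-\nu)|V\sm X|<|Y|$. If $X$ or $Y$ has size at most $\tau m$, then~\eqref{eq:cut} follows from~\eqref{eq:small}. Otherwise it follows from~\ref{E3}, because $|X|+|Y|\ge(1-\nu)m$.

The matrix $P=P'+P''$ is doubly stochastic with entries at most $2/(\nu d)$, so~\ref{E2} gives~\ref{P1}. For~\ref{P2}, note that $\|P-\J/m\|$ is the second largest eigenvalue of
\[A=\begin{pmatrix}0&P\\P^{\mathsf T}&0\end{pmatrix}.\]
A set $\Sigma$ of at most $m$ indices of $A$ consists of a set $S$ of rows of $P$ and a set $T$ of columns of $P$. By symmetry we may assume $|T|\le|S|$. The weight leaving $\Sigma$ is at least $P(S,V\sm T)$. If $|S|\le\sigma m$, then by~\ref{P1} this is at least $|S|/2\ge|\Sigma|/4$. Otherwise $e(S,V\sm T)\ge\theta dm$. This follows from~\eqref{eq:small} if $|S|\le\tau m$, and from~\ref{E3} if $|S|>\tau m$, since $|V\sm T|\ge m/2\ge\tau m$. At least half of these edges were not deleted, so $P'(S,V\sm T)\ge\nu\theta m/(2L)$. Now Theorem~\ref{thm:cheeger}, with $\phi=\nu\theta/(2L)$, gives~\ref{P2} with $\gamma=\phi^2/2$.
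\end{proof}

\begin{lemma}\label{lem:cover}
Given $\alpha$ and $C$, let $m$ be large. If an $m$-vertex digraph supports a doubly stochastic matrix $P$ with entries at most $Cm^{-\alpha}$, then its vertex set can be partitioned into at most $4m^{1-\alpha/4}$ paths.
\end{lemma}

\begin{proof}
Let $h=\lceil m^{\alpha/4}\rceil$, and place each vertex independently and uniformly into one of $V_1,\dots,V_h$. By Theorem~\ref{thm:chernoff}, a.a.s.\ all the numbers $P(v,V_j)$ and $P(V_j,v)$ are $(1\pm1/h)/h$. Fix such a partition. Summing over $v$ gives $|V_h|\le2m/h$.

For $j<h$, give each edge $uv$ from $V_j$ to $V_{j+1}$ the weight $\frac{h^2}{h+1}P(u,v)$. At most weight $1$ enters each vertex, and at most weight $1$ leaves it. At least $1-2/h$ leaves each vertex outside $V_h$, so the total weight is at least $m-4m/h$. Since the bipartite matching polytope is integral, we can select at least $m-4m/h$ of these edges with distinct tails and distinct heads. They contain no cycle, so they partition the vertex set into at most $4m/h$ paths.
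\end{proof}

\subsection{Connecting lemma}

For an $m$-vertex digraph, let $\ell$ be the least odd integer which is at least $\log^2m$, and let $t=2\ell$. A \emph{pattern} is a sequence of $t+1$ directions, each forwards or backwards. A \emph{link} from $x$ to $y$ with a given pattern is a sequence $x=z_0,z_1,\dots,z_t,z_{t+1}=y$ in which $z_1,\dots,z_t$ are distinct and each $z_{j-1}$ is joined to $z_j$ by an edge in the $j$th direction. Its \emph{interior} is $\{z_1,\dots,z_t\}$.

We call a vertex set $R$ \emph{$q$-connecting} if the following holds for every pattern and every integer $q'\le q$. Given distinct vertices $x_1,\dots,x_{q'}$ and distinct vertices $y_1,\dots,y_{q'}$, all outside $R$, there are links with this pattern from each $x_i$ to $y_i$ whose interiors are pairwise disjoint subsets of $R$. Here we allow $x_i=y_j$ for any $i$ and $j$.

\begin{lemma}[Connecting Lemma]\label{lem:connect}
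Fix $\alpha,C,\gamma>0$ and $0<\beta\le\alpha/4$. Let $D$ be an $m$-vertex digraph which supports an $(\alpha,C,\gamma)$-mixing matrix, and let $R$ contain each vertex independently with probability $tm^{-\beta}$. Then a.a.s.\ $R$ is $m^{1-5\beta/\alpha}$-connecting.
\end{lemma}

The proof is in Section~\ref{sec:connect}.

\subsection{Reservoir path}

A path $\Qres$ is a \emph{reservoir path for $R$} if all vertices of $R$ are internal vertices of $\Qres$, and for each $R'\subseteq R$ some path with the same first and last vertices as $\Qres$ has vertex set $V(\Qres)\sm R'$.

\begin{lemma}[Reservoir Lemma]\label{lem:reservoir}
Let $R$, $W_1$ and $W_2$ be disjoint nonempty vertex sets in a digraph. If $W_1$ and $W_2$ are $\ell|R|$-connecting, then there is a reservoir path for $R$ within $R\cup W_1\cup W_2$.
\end{lemma}

The proof is in Section~\ref{sec:reservoir}. We can now combine these tools.

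\begin{proof}[Proof of Lemma~\ref{lem:ham}]
Let $D$ be an $(\alpha,K,\tau,\nu)$-expander on $m$ vertices. By Lemma~\ref{lem:weights}, it supports a mixing matrix. Place each vertex independently into at most one of $R$, $W_1$ and $W_2$, with probability $tm^{-\alpha^2/25}$ for $R$ and $tm^{-\alpha^3/150}$ for each $W_i$. By Lemma~\ref{lem:connect} and Theorem~\ref{thm:chernoff}, we can fix an outcome with the following properties.
\begin{itemize}
\item The set $R$ is $m^{1-\alpha/5}$-connecting, and each $W_i$ is $m^{1-\alpha^2/30}$-connecting.
\item We have $0<\ell|R|\le m^{1-\alpha^2/30}$ and $|R\cup W_1\cup W_2|=o(m)$.
\item Every vertex has at least $d/2$ inneighbours and $d/2$ outneighbours outside $R\cup W_1\cup W_2$.
\end{itemize}
Let $\Qres$ be given by Lemma~\ref{lem:reservoir}. Then $D-V(\Qres)$ is an $(\alpha,2K,2\tau,\nu/2)$-expander, with $d/2$ in place of $d$. By Lemmas~\ref{lem:weights} and~\ref{lem:cover}, its vertices can be partitioned into at most $4m^{1-\alpha/4}$ paths.

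Arrange these paths and $\Qres$ in a cyclic order. There are fewer than $m^{1-\alpha/5}$ of them, and their ends lie outside $R$. So we can join the last vertex of each to the first vertex of the next, by forward links with disjoint interiors in $R$. Let $R'$ be the union of these interiors. Replacing $\Qres$ by the path on $V(\Qres)\sm R'$ gives a Hamilton cycle.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Decreasing $\alpha$ or $M$ preserves sparseness. We may therefore assume that $\alpha,\eps\le1$, that $M=n/2$ in case~(a), and that $M=n/(3-\eps)$ in case~(b). Thus $n/3\le M\le n/2$.

Suppose the theorem fails for some $\alpha$ and $\eps$. Then there is a sequence of counterexamples $G$ with $n\to\infty$, either all in case~(a) or all in case~(b). Asymptotic notation refers to this sequence. We pass to subsequences freely, so that each bounded nonnegative quantity we consider is either $o(1)$ or $\Omega(1)$. Write $V=V(G)$.

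By averaging~\eqref{eq:sparse} over the sets $S=T$ of size $\lfloor M\rfloor$, we get $e(V,V)\le4dn$. It follows that
\begin{equation}\label{eq:all}
e(S,T)\le144\,ds\,(s/n)^\alpha\qquad\text{whenever $|S|,|T|\le s$.}
\end{equation}
Indeed, if $|S\cup T|\le M$ then we apply~\eqref{eq:sparse} to $S\cup T$, and otherwise $s\ge n/6$ and the right-hand side is at least $4dn$. In particular $d=\Omega(n^\alpha)$. As in~\eqref{eq:touch}, any set of $o(n)$ vertices meets only $o(dn)$ edges. We use this fact throughout.

\medskip\noindent\textbf{Sets which do not expand.}

\begin{claim}\label{cl:tight}
Suppose that $|S|=\Omega(n)$, that $|T|\le|S|+o(n)$, and that $e(S,V\sm T)=o(dn)$. Put $I=S\sm T$ and $J=T\sm S$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|I|,|J|=o(n)$ and $|S|\ge M-o(n)$.
\item $M-o(n)\le|J|\le|I|+o(n)$ and $e(I,V\sm J)=o(dn)$.
\end{enumerate}
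In either case $|T|\ge M-o(n)$.
\end{claim}

\begin{proof}
We have $|J|\le|I|+o(n)$. If $|I|=o(n)$, then $e(S,S)\ge d|S|-o(dn)$, and~\eqref{eq:sparse} gives~(i).

Suppose that $|I|=\Omega(n)$. Both $e(I,V\sm T)$ and $e(I,S)$ are at most $e(S,V\sm T)$, so $e(I,V\sm J)=o(dn)$. Hence $e(I,J)=\Omega(dn)$, which forces $|J|=\Omega(n)$. Let $s=\min\{|I|,|J|\}=|J|-o(n)$, and take $s$-element sets $I'\subseteq I$ and $J'\subseteq J$. These are disjoint and satisfy $e(I',J')\ge ds-o(dn)$. By~\eqref{eq:sparse} we have $s\ge M-o(n)$, which gives~(ii).
\end{proof}

Let $U$ and $W$ be vertex sets of the same size $m$, not necessarily disjoint. We call $(U,W)$ a \emph{Hamiltonian pair} if for all labellings $U=\{u_1,\dots,u_m\}$ and $W=\{w_1,\dots,w_m\}$, the digraph on $[m]$ with edge set $\{ij:u_iw_j\in E(G)\}$ is Hamiltonian. This property is symmetric in $U$ and $W$. We say that the pair has \emph{large degrees} if, for some constant $0<c\le1$, each vertex of $U$ has at least $cd$ neighbours in $W$ and each vertex of $W$ has at least $cd$ neighbours in $U$.

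\begin{claim}\label{cl:hole}
If $m=\Omega(n)$ and $(U,W)$ has large degrees but is not a Hamiltonian pair, then there are $X\subseteq U$ and $Y\subseteq W$ with
\[|X|,|Y|=\Omega(n),\qquad|X|+|Y|\ge m-o(n)\qquad\text{and}\qquad e(X,Y)=o(dn)\,.\]
\end{claim}

\begin{proof}
Take labellings whose digraph is not Hamiltonian. By~\eqref{eq:all}, it satisfies~\ref{E1} and~\ref{E2} with $cd$ in place of $d$ and with $K=144/c$. Fix $\tau>0$ with $8K(4\tau)^\alpha\le1$. By Lemma~\ref{lem:ham}, for each fixed $\nu>0$ property~\ref{E3} fails once $n$ is large. So it fails for some $\nu=o(1)$.
\end{proof}

\begin{claim}\label{cl:pair}
If $\Omega(n)\le m\le n-M+o(n)$, the pair $(U,W)$ has large degrees, and $e(U,V\sm W)=o(dn)$, then $(U,W)$ is a Hamiltonian pair.
\end{claim}

\begin{proof}
Otherwise take $X$ and $Y$ from Claim~\ref{cl:hole}. Claim~\ref{cl:tight}, with $S=X$ and $T=W\sm Y$, gives $m-|Y|\ge M-o(n)$. In case~(a) this contradicts $m\le M+o(n)$.

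In case~(b), regularity gives $e(W,V\sm U)=e(U,V\sm W)=o(dn)$. So by symmetry we also have $m-|X|\ge M-o(n)$. Adding the two inequalities gives $m\ge2M-o(n)$, whereas $n-M=(2-\eps)M$.
\end{proof}

Since $G$ is not Hamiltonian, $(V,V)$ is not a Hamiltonian pair. Take $X$ and $Y$ from Claim~\ref{cl:hole}, and apply Claim~\ref{cl:tight} with $S=X$ and $T=V\sm Y$. We treat its two outcomes in turn.

\medskip\noindent\textbf{The nearly disconnected case.}
Suppose that~(i) holds. Then $e(X,V\sm X)=o(dn)$, and both $X$ and $V\sm X$ have size $\Omega(n)$. By Claim~\ref{cl:tight}, both have size at least $M-o(n)$.

Starting from this partition, as long as some vertex has fewer than $d/3$ neighbours in its own class, move it to the other class. Each move reduces the number of crossing edges by at least $d/3$, so we make $o(n)$ moves. Let $(A,B)$ be the final partition. Then $e(A,B)=o(dn)$ and $|A|,|B|\le n-M+o(n)$.

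As $G$ is $2$-connected, there are disjoint edges $a_1b_1$ and $a_2b_2$ with $a_1,a_2\in A$ and $b_1,b_2\in B$. By Claim~\ref{cl:pair}, $(A\sm\{a_2\},A\sm\{a_1\})$ is a Hamiltonian pair. Label it so that $u_1=a_1$, $w_1=a_2$ and $u_i=w_i$ for all $i>1$. A Hamilton cycle in the resulting digraph gives a Hamilton path of $G[A]$ from $a_1$ to $a_2$. In the same way we find a Hamilton path of $G[B]$ from $b_1$ to $b_2$. Hence $G$ is Hamiltonian, a contradiction.

\medskip\noindent\textbf{A nearly independent half.}
From now on suppose that~(ii) holds. We first check that $|I|=n/2+o(n)$. In case~(a) this is immediate, since $I$ and $J$ are disjoint. In case~(b), we have $d|J|\ge e(I,J)\ge d|I|-o(dn)$. Thus $|J|=|I|+o(n)$ and $e(J,V\sm I)=o(dn)$. So only $o(dn)$ edges leave the set $V\sm(I\cup J)$. This set has at most $(1-\eps)M+o(n)$ vertices, and therefore by Claim~\ref{cl:tight} it has $o(n)$ vertices, as needed.

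By changing $I$ in $o(n)$ vertices, we obtain a partition $(A_0,B_0)$ of $V$ with
\[|A_0|=\lceil n/2\rceil\qquad\text{and}\qquad e(A_0,A_0)=o(dn)\,.\]
Set $\eta=\alpha/100$.

\begin{claim}\label{cl:low}
Only $o(n)$ vertices of $B_0$ have fewer than $2\eta d$ neighbours in $A_0$.
\end{claim}

\begin{proof}
In case~(b), this holds because $e(B_0,B_0)\le e(A_0,A_0)$. In case~(a), suppose that there are $\lambda n/2$ such vertices, and let $T$ be the rest of $B_0$. Then $e(A_0,T)\ge d|A_0|(1-2\eta\lambda-o(1))$, so $T$ is nonempty. By averaging, some $S\subseteq A_0$ with $|S|=|T|$ has
\[e(S,T)\ge d|T|\big(1-2\eta\lambda-o(1)\big)\,.\]
But $|T|\le(1-\lambda)M$, so~\eqref{eq:sparse} gives $e(S,T)\le d|T|(1-\alpha\lambda)$. Hence $\lambda=o(1)$.
\end{proof}

The next claim is where we need the exact bound $n\le2M$.

\begin{claim}\label{cl:edges}
If $(L,S)$ is a partition of $V$ with $|S|\ge n/3$ and $|L|-|S|=r\ge0$, then $G[L]$ has at least $\alpha dr/6$ edges.
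\end{claim}

\begin{proof}
In case~(b), we have $e(L,L)-e(S,S)=dr$. In case~(a), choose $L'\subseteq L$ with $|L'|=|S|$. Since $|S|/M=1-r/n$, by~\eqref{eq:sparse} we have $e(L',S)\le d|S|(1-\alpha r/n)$. The minimum degree now gives $e(L',L)\ge\alpha dr|S|/n\ge\alpha dr/3$.
\end{proof}

\medskip\noindent\textbf{The exceptional vertices.}
Let $Z_0$ consist of the vertices in Claim~\ref{cl:low} and the vertices of $A_0$ with more than $\eta d$ neighbours in $A_0$. If $e(B_0,B_0)=o(dn)$, we also include the vertices of $B_0$ with more than $\eta d$ neighbours in $B_0$. Then $|Z_0|=o(n)$.

Starting from $Z_0$, repeatedly add any vertex with more than $\eta d$ neighbours in the current set, and call the result $Z$. We have $|Z|\le2|Z_0|$. Otherwise at some stage $2|Z_0|$ vertices would span more than $\eta d|Z_0|$ edges, contrary to~\eqref{eq:all}.

Again by~\eqref{eq:all}, every nonempty subset of $Z$ induces a graph of average degree at most $\eta d$. So we can list $Z$ as $v_1,\dots,v_z$ in such a way that each $v_i$ has at most $\eta d$ neighbours among $v_{i+1},\dots,v_z$. We call all other neighbours of $v_i$, including those outside $Z$, its \emph{earlier} neighbours. There are at least $(1-\eta)d$ of them.

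We call a partition $(A,B)$ of $V$ \emph{admissible} if it agrees with $(A_0,B_0)$ outside $Z$, and each $v_i$ has at least $\eta d$ earlier neighbours in the opposite class. A vertex outside $Z$ has at least $2\eta d$ neighbours across $(A_0,B_0)$ and at most $\eta d$ neighbours in $Z$. So in an admissible partition, every vertex has at least $\eta d$ neighbours in the opposite class. Both classes have size $n/2+o(n)$.

The following argument adapts the usual way of recolouring a degenerate graph; see~\cite{DFFV}.

\begin{claim}\label{cl:move}
Any two admissible partitions are joined by a sequence of admissible partitions in which each step moves a single vertex.
\end{claim}

\begin{proof}
We prove this for partitions of $V\sm\{v_{i+1},\dots,v_z\}$, by induction on $i$. The definition of admissibility makes sense for these, and the case $i=0$ is trivial. Given two admissible partitions, take a sequence of moves joining their restrictions to the vertices other than $v_i$. We follow this sequence, starting with $v_i$ in its initial class.

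Suppose that the next move would leave $v_i$ with fewer than $\eta d$ earlier neighbours in the opposite class. Then at present $v_i$ has at least $(1-2\eta)d-1\ge\eta d+1$ earlier neighbours in its own class. We move $v_i$ first and then make the planned move. Both new partitions are admissible, since the position of $v_i$ does not affect the conditions at $v_1,\dots,v_{i-1}$. At the end of the sequence, we move $v_i$ to its target class if it is not already there.
\end{proof}

\begin{claim}\label{cl:balance}
There is an admissible partition whose classes can be named $L$ and $S$ so that $|L|\ge|S|$ and $G[L]$ has a matching with $|L|-|S|$ edges.
\end{claim}

\begin{proof}
By Claim~\ref{cl:edges}, an admissible partition with $|L|-|S|=r\ge0$ has such a matching if $r\le1$. It also has one if $G[L]$ has maximum degree at most $2\eta d$, since then a maximal matching has at least $(\alpha dr/6)/(4\eta d)\ge r$ edges.

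Form a partition $(A_1,B_1)$ by keeping $(A_0,B_0)$ outside $Z$ and placing $v_1,\dots,v_z$ in order. We put $v_i$ in $B_1$ if it has at least $\eta d$ earlier neighbours in $A_1$, and in $A_1$ otherwise. This partition is admissible, and $G[A_1]$ has maximum degree at most $2\eta d$. So we may assume $|A_1|<|B_1|$.

Form $(A_2,B_2)$ in the same way, but now put each $v_i$ in $A_2$ whenever this is allowed. Suppose that $|B_2|\ge|A_2|$. If $e(B_0,B_0)=o(dn)$, then $G[B_2]$ has maximum degree at most $2\eta d$ and we are done. Otherwise $G[B_2]$ has $\Omega(dn)$ edges. These cannot be covered by $o(n)$ vertices, so $G[B_2]$ has a matching of size $\Omega(n)$, and again we are done.

We may thus assume that $|A_1|-|B_1|<0<|A_2|-|B_2|$. Each move in Claim~\ref{cl:move} changes $|A|-|B|$ by $2$, so some admissible partition has classes whose sizes differ by at most $1$.
\end{proof}

\medskip\noindent\textbf{Completing the cycle.}
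Take $L$, $S$ and the matching from Claim~\ref{cl:balance}. The matching edges and the unmatched vertices of $L$ form $m=|S|$ disjoint paths. Orient these independently at random, and let $L^-$ and $L^+$ be their sets of first and last vertices. Each vertex of $S$ has in expectation at least $\eta d/2$ neighbours in each of $L^-$ and $L^+$. By Theorem~\ref{thm:chernoff}, we can choose the orientations so that all these numbers are at least $\eta d/3$.

Now $(L^+,S)$ and $(S,L^-)$ have large degrees. In each pair, one set differs from $A_0$ in $o(n)$ vertices, and the other differs from $B_0$ in $o(n)$ vertices. Since $m\le n/2\le n-M$, Claim~\ref{cl:pair} applies, with $U$ the set close to $A_0$. So both are Hamiltonian pairs.

In particular, $G$ has a perfect matching between $L^+$ and $S$. Adding it to our paths, we obtain a partition of $V$ into $m$ paths, the $i$th running from some $w_i\in L^-$ to some $u_i\in S$. As $(S,L^-)$ is a Hamiltonian pair, these paths can be joined into a Hamilton cycle of $G$. This contradiction completes the proof.\qed

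\section{Graphs with forbidden subgraphs}\label{sec:apps}

\begin{lemma}\label{lem:girthsparse}
Let $d\ge4$. If $G$ has girth at least $2k+1$, or if $k=2$ and $G$ is $C_4$-free, then $G$ is $\big(d,M_k(d),\frac1{2k}\big)$-sparse.
\end{lemma}

\begin{proof}
Let $M=M_k(d)\le d^k$. Let $S$ and $T$ be equal or disjoint sets of size $s$, where $1\le s\le M$, and put $x=e(S,T)/s$. We must show that $x\le d(s/M)^{1/(2k)}$. The right-hand side is at least $\sqrt d$, so we may assume $x\ge2$.

We have $s\ge M_k(x)$. Under the girth assumption, this follows from Theorem~\ref{thm:moore}, applied to $G[S]$ or to the bipartite graph between $S$ and $T$, which has girth at least $2k+2$. If $G$ is $C_4$-free, then counting paths of length two with middle vertex in $S$ and ends in $T$ gives $s\binom x2\le\binom s2$, which says that $s\ge M_2(x)$.

In particular $x\le d$. Since $(y-1)/y^2$ is decreasing for $y\ge2$, we have $x-1\ge(x/d)^2(d-1)$. Hence $s\ge M_k(x)\ge(x/d)^{2k}M$.
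\end{proof}

In the proofs below, we use the following observation. If an $n$-vertex graph $G$ of minimum degree at least $2$ is not $2$-connected, then for some vertex $v$ the graph $G-v$ has a component whose vertex set $A$ satisfies $|A|\le(n-1)/2$.

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:girthsparse}, it suffices to show that the graph is $2$-connected. Otherwise take $v$ and $A$ as above, so that $|A|<M_k(d)$. By the girth condition, any vertex of $A$ is the root of a tree of depth $k$ in which the root has $d$ children and each other vertex of depth less than $k$ has $d-1$ children. At least $d-1$ branches at the root avoid $v$, and so lie in $A$. Together with the root, they contain at least $M_k(d)$ vertices, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C4}]
Again it suffices to show that the graph is $2$-connected. Otherwise take $v$ and $A$ as above, so that $|A|\le d^2-d$, and put $A'=A\sm N(v)$. Each vertex of $A$ has at most one neighbour in $N(v)$, and hence has a neighbour in $A'$.

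Let $x\in A'$. At least $d(d-1)$ paths of length two start at $x$. Their ends are distinct and lie in $(A\cup\{v\})\sm\{x\}$, which has at most $d(d-1)$ elements. So equality holds. Thus $x$ and all its neighbours have degree $d$, and $x$ has exactly one common neighbour with each other vertex of $A\cup\{v\}$. In particular $N(x)$ induces a perfect matching, and $d$ is even.

Suppose that some $y\in A\cap N(v)$ has no common neighbour with $v$. Then $N(y)\sm\{v\}$ consists of $d-1$ vertices of $A'$. Each has exactly one common neighbour with $y$, and this is not $v$. So these vertices induce a perfect matching, which is impossible as $d-1$ is odd.

Therefore any two vertices of $G[A\cup\{v\}]$ have exactly one common neighbour in this graph. By the friendship theorem of Erd\H{o}s, R\'enyi and S\'os~\cite{ERS}, such a graph is a union of triangles sharing one vertex. This contradicts the minimum degree.
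\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:F} and~\ref{cor:regular}]
In Corollary~\ref{cor:F}, put $M=n/2$ and $d=(c+\eps)M^\beta$. For some constant $s_0$, the average degrees in the hypothesis are at most $\max\{s_0,(c+\eps/2)s^\beta\}$. If $n$ is large and $1\le s\le M$, this is at most $d(s/M)^{\beta/2}$, so the graph is $(d,M,\beta/2)$-sparse. It is also less than $d-1$, so no set $A$ as above exists and the graph is $2$-connected. Now Theorem~\ref{thm:main}(a) applies.

Corollary~\ref{cor:regular} follows from Theorem~\ref{thm:main}(b) and Lemma~\ref{lem:girthsparse}, since $M_k(d)=(1-o(1))d^k$.
\end{proof}

\section{Connecting within a random set}\label{sec:connect}

We split $R$ into layers, and show that a walk through the layers mixes rapidly and usually avoids any given small set. Theorem~\ref{thm:haxell} then supplies disjoint links. Random walks are used to find Hamilton cycles in~\cite{BJ}, inheritance of a spectral gap by random subsets is used in~\cite{FHMV}, and Haxell's condition is used to make connections in~\cite{FSST}.

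\begin{proof}[Proof of Lemma~\ref{lem:connect}]
\textbf{Properties of the layers.}
We may assume $\gamma\le1/2$. Let $P$ be the mixing matrix, and put
\[B=P-\J/m,\qquad\rho=m^{-\beta},\qquad\delta=m^{-\alpha/8},\qquad w=Cm^{-\alpha}.\]
Note that $\delta^2\rho^2/w\ge m^{\alpha/4}/C$. Place each vertex of $R$ independently and uniformly into one of $R_1,\dots,R_t$. We claim that a.a.s.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} $P(v,R_j)$ and $P(R_j,v)$ are $(1\pm\delta)\rho$ for all $v$ and $j$, and
\item\label{R2} $\|B[R_i,R_j]\|\le(1-\gamma/2)\rho$ for all $i\neq j$.
\end{enumerate}

Property~\ref{R1} follows from Theorem~\ref{thm:chernoff}, and summing over $v$ gives $|R_j|=(1\pm\delta)\rho m$. For~\ref{R2}, observe that each row and each column of $B$ has squared norm at most $w$. Writing $b_u$ for the rows, the matrix $\sum_{u\in R_i}b_u^{\mathsf T}b_u$ has expectation $\rho B^{\mathsf T}B$. So Theorem~\ref{thm:chernoff} gives
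\[\|B[R_i,V]\|^2\le(1+\delta)\rho(1-\gamma)^2\,.\]
Condition on such a set $R_i$. Each other vertex lies in $R_j$ independently with probability $\rho/(1-\rho)$. The same argument, applied to the columns of $B[R_i,V\sm R_i]$, gives
\[\|B[R_i,R_j]\|^2\le\frac{(1+\delta)^2}{1-\rho}\,\rho^2(1-\gamma)^2\,.\]
Each of these steps fails with probability $\exp(-\Omega(m^{\alpha/4}))$, so a union bound gives~\ref{R2}.

Fix layers satisfying~\ref{R1} and~\ref{R2}. Fix also a pattern and vertices $x_i$ and $y_i$ as in the definition of a connecting set. Let $I$ be a nonempty set of indices and let $Z\subseteq R$ have size at most $2t|I|$. Since $|I|\le m^{1-5\beta/\alpha}$, we have
\begin{equation}\label{eq:Z}
(|Z|/m)^\alpha\le2t\rho^5\,.
\end{equation}
By Theorem~\ref{thm:haxell}, it suffices to find, for some $i\in I$, a link from $x_i$ to $y_i$ with $z_j\in R_j\sm Z$ for every $j\in[t]$.

Let $P_j=P$ if the $j$th direction is forwards, and $P_j=P^{\mathsf T}$ otherwise. A \emph{$j$-route} is a sequence $z_0,\dots,z_j$ with $z_h\in R_h$ for $1\le h\le j$. Its \emph{weight} is $\prod_{h=1}^j\rho^{-1}P_h(z_{h-1},z_h)$. A route of positive weight follows the pattern. Let $\mu_j^x(v)$ be the total weight of the $j$-routes from $x$ to $v$. By~\ref{R1}, we have $\sum_v\mu_j^x(v)=1\pm2t\delta$.

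\medskip\noindent\textbf{Mixing.}
Fix $x$. For $j\ge1$, regard $\mu_j^x$ as a row vector on $R_j$. Let $u_j$ be the vector on $R_j$ with all entries $1/(\rho m)$, and put $f_j=\mu_j^x-u_j$. With $N_j=\rho^{-1}P_{j+1}[R_j,R_{j+1}]$, we have
\[f_{j+1}=f_j\Big(N_j-\frac{\J}{\rho m}\Big)+\Big(\sum_vf_j(v)\Big)u_{j+1}+\big(u_jN_j-u_{j+1}\big)\,.\]
We bound the first term using~\ref{R2}. By~\ref{R1}, the other two have norms at most $3t\delta\|u_{j+1}\|$ and $\delta\|u_{j+1}\|$, where $\|u_{j+1}\|\le2/\sqrt{\rho m}$. Therefore
\[\|f_{j+1}\|\le(1-\gamma/2)\|f_j\|+8t\delta/\sqrt{\rho m}\,.\]
As $\|f_1\|\le4$ and $\ell\ge\log^2m$, it follows that $\|f_j\|=o(1/\sqrt{\rho m})$ for $\ell\le j\le t$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mix}
\sum_{v\in R_j}\Big|\mu_j^x(v)-\frac1{\rho m}\Big|=o(1)\qquad\text{for $\ell\le j\le t$.}
\end{equation}

\medskip\noindent\textbf{Avoiding $Z$.}
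Let $\mu_j=\sum_{i\in I}\mu_j^{x_i}$, which has total mass at most $2|I|$. As the $x_i$ are distinct, the values of $\mu_0$ are at most $1$ and those of $\mu_1$ are at most $1/\rho$. By~\ref{R1}, each further step increases the maximum value by a factor of at most $1+\delta$. So every value of every $\mu_j$ is at most $2/\rho$.

Fix $j\in[t]$ and let $Z'=\{v:P_j(v,Z)>\rho^2\}$. We claim that $|Z'|\le\rho^2|Z|$. Otherwise $Z$ is nonempty, and we choose $Z''\subseteq Z'$ of size $\min\{|Z'|,|Z|\}$. Then~\ref{P1} and~\eqref{eq:Z} give
\[\rho^4|Z|<P_j(Z'',Z)\le2Ct\rho^5|Z|\,,\]
which is false for large $m$. We now separate the routes according to whether $z_{j-1}$ lies in $Z'$, and obtain
\[\mu_j(Z)\le(1+\delta)\mu_{j-1}(Z')+2\rho|I|\le4\rho|Z|+2\rho|I|\le10t\rho|I|\,.\]
By~\ref{R1}, it follows that the $\ell$-routes which start at some $x_i$ with $i\in I$ and meet $Z$ have total weight at most $20t^2\rho|I|=o(|I|)$.

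So for more than half of the indices $i\in I$, the $\ell$-routes from $x_i$ which meet $Z$ have total weight at most $1/10$. For each such $i$, by~\eqref{eq:mix}, more than half of the vertices of $R_\ell$ can be reached from $x_i$ by a route of positive weight which avoids $Z$.

The same argument applies to routes from the $y_i$ through $R_t,R_{t-1},\dots,R_\ell$, following the pattern in reverse. Hence some index $i\in I$ works for both ends, and some vertex of $R_\ell$ can be reached from both $x_i$ and $y_i$. The two routes to this vertex form the required link.
\end{proof}

\section{Proof of the reservoir lemma}\label{sec:reservoir}

For each $u\in R$ we build a small structure which can be traversed with or without $u$, and we join these structures in a row. Each consists of a cycle whose edges alternate in direction except at $u$, together with paths between its vertices. Similar absorbers for digraphs were used by Ferber, Nenadov, Noever, Peter and \v{S}kori\'c~\cite{FNNPS}.

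\begin{proof}[Proof of Lemma~\ref{lem:reservoir}]
Consider the alternating pattern of length $2\ell+1$ which begins and ends forwards. For each $u\in R$, choose a link from $u$ to $u$ with this pattern, so that the interiors are disjoint subsets of $W_1$. Name the vertices of the link at $u$ as follows:
\[u\to b_0\leftarrow a_{\ell-1}\to b_{\ell-1}\leftarrow a_{\ell-2}\to\dots\to b_1\leftarrow a_0\to u\,.\]
Thus we have the edges $a_0u$ and $ub_0$, the edges $a_jb_j$ for $1\le j\le\ell-1$, and the edges $a_jb_{j+1}$ for all $j$, with indices taken modulo $\ell$.

Order $R$ arbitrarily. For each $u\in R$ and $0\le j\le\ell-2$, we ask for a forward link from $b_j$ to $a_{j+1}$, whose interior we call $Q_j$. For each $u$ but the last, we also ask for a forward link from its vertex $b_{\ell-1}$ to the vertex $a_0$ of the next member of $R$. These are fewer than $\ell|R|$ pairs, with distinct first vertices and distinct last vertices, all in $W_1$. So we can find all these links with disjoint interiors in $W_2$.

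For each $u$, the structure now contains the path
\[a_0\,u\,b_0\,Q_0\,a_1\,b_1\,Q_1\cdots Q_{\ell-2}\,a_{\ell-1}\,b_{\ell-1}\,.\]
Since $\ell$ is odd, it also contains the path
\[a_0\,b_1\,Q_1\,a_2\,b_3\,Q_3\cdots Q_{\ell-2}\,a_{\ell-1}\,b_0\,Q_0\,a_1\,b_2\,Q_2\cdots Q_{\ell-3}\,a_{\ell-2}\,b_{\ell-1}\,.\]
The second path has the same ends as the first, and the same vertices apart from $u$. Let $\Qres$ be the concatenation of the first paths, over all $u\in R$, along the links between them. To release a set $R'\subseteq R$, use the second path instead for each $u\in R'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKP} P.~Allen, J.~B\"ottcher, Y.~Kohayakawa, and Y.~Person, \emph{Tight Hamilton cycles in random hypergraphs}, Random Structures Algorithms \textbf{46} (2015), 446--465.

\bibitem{APP} P.~Allen, O.~Parczyk, and V.~Pfenninger, \emph{Resilience for tight Hamiltonicity}, arXiv preprint, 2021.

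\bibitem{AHL} N.~Alon, S.~Hoory, and N.~Linial, \emph{The Moore bound for irregular graphs}, Graphs Combin. \textbf{18} (2002), 53--57.

\bibitem{Benson} C.~T. Benson, \emph{Minimal regular graphs of girths eight and twelve}, Canad. J. Math. \textbf{18} (1966), 1091--1094.

\bibitem{BJ} D.~Brada\v{c} and O.~Janzer, \emph{Hamiltonicity of regular sublinear expanders}, arXiv:2605.15043.

\bibitem{Brown} W.~G. Brown, \emph{On graphs that do not contain a Thomsen graph}, Canad. Math. Bull. \textbf{9} (1966), 281--285.

\bibitem{Conlon} D.~Conlon, \emph{Combinatorial theorems relative to sparse sets}, arXiv:2608.01525.

\bibitem{CFSZ} D.~Conlon, J.~Fox, B.~Sudakov, and Y.~Zhao, \emph{The regularity method for graphs with few 4-cycles}, J. Lond. Math. Soc. (2) \textbf{104} (2021), 2376--2401.

\bibitem{Dirac} G.~A. Dirac, \emph{Some theorems on abstract graphs}, Proc. London Math. Soc. (3) \textbf{2} (1952), 69--81.

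\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy, and B.~Sudakov, \emph{Hamiltonicity of expanders: optimal bounds and applications}, arXiv:2402.06603.

\bibitem{DFFV} M.~Dyer, A.~D. Flaxman, A.~M. Frieze, and E.~Vigoda, \emph{Randomly coloring sparse random graphs with fewer colors than the maximum degree}, Random Structures Algorithms \textbf{29} (2006), 450--465.

\bibitem{EM} M.~N. Ellingham and D.~K. Menser, \emph{Girth, minimum degree, and circumference}, J. Graph Theory \textbf{34} (2000), 221--233.

\bibitem{ERS} P.~Erd\H{o}s, A.~R\'enyi, and V.~T. S\'os, \emph{On a problem of graph theory}, Studia Sci. Math. Hungar. \textbf{1} (1966), 215--235.

\bibitem{FHMV} A.~Ferber, J.~Han, D.~Mao, and R.~Vershynin, \emph{Hamiltonicity of sparse pseudorandom graphs}, arXiv:2402.06177.

\bibitem{FNNPS} A.~Ferber, R.~Nenadov, A.~Noever, U.~Peter, and N.~\v{S}kori\'c, \emph{Robust Hamiltonicity of random directed graphs}, J. Combin. Theory Ser. B \textbf{126} (2017), 1--23.

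\bibitem{FSST} M.~Fischer, N.~\v{S}kori\'c, A.~Steger, and M.~Truji\'c, \emph{Triangle resilience of the square of a Hamilton cycle in random graphs}, J. Combin. Theory Ser. B \textbf{152} (2022), 171--220.

\bibitem{FHR} H.~L. Fu, K.~C. Huang, and C.~A. Rodger, \emph{Connectivity of cages}, J. Graph Theory \textbf{24} (1997), 187--191.

\bibitem{Fur1} Z.~F\"uredi, \emph{New asymptotics for bipartite Tur\'an numbers}, J. Combin. Theory Ser. A \textbf{75} (1996), 141--144.

\bibitem{Fur2} Z.~F\"uredi, \emph{An upper bound on Zarankiewicz' problem}, Combin. Probab. Comput. \textbf{5} (1996), 29--33.

\bibitem{Haxell} P.~E. Haxell, \emph{A condition for matchability in hypergraphs}, Graphs Combin. \textbf{11} (1995), 245--248.

\bibitem{Jackson} B.~Jackson, \emph{Hamilton cycles in regular 2-connected graphs}, J. Combin. Theory Ser. B \textbf{29} (1980), 27--46.

\bibitem{KLO} D.~K\"uhn, J.~Lapinskas, and D.~Osthus, \emph{Optimal packings of Hamilton cycles in graphs of high minimum degree}, Combin. Probab. Comput. \textbf{22} (2013), 394--416.

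\bibitem{KLOS} D.~K\"uhn, A.~Lo, D.~Osthus, and K.~Staden, \emph{The robust component structure of dense regular graphs and applications}, Proc. Lond. Math. Soc. (3) \textbf{110} (2015), 19--56.

\bibitem{KOT} D.~K\"uhn, D.~Osthus, and A.~Treglown, \emph{Hamiltonian degree sequences in digraphs}, J. Combin. Theory Ser. B \textbf{100} (2010), 367--380.

\bibitem{LS} C.~Lee and B.~Sudakov, \emph{Dirac's theorem for random graphs}, Random Structures Algorithms \textbf{41} (2012), 293--305.

\bibitem{Ore} O.~Ore, \emph{On a graph theorem by Dirac}, J. Combin. Theory \textbf{2} (1967), 383--392.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.

\bibitem{SJ} A.~Sinclair and M.~Jerrum, \emph{Approximate counting, uniform generation and rapidly mixing Markov chains}, Inform. and Comput. \textbf{82} (1989), 93--133.

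\bibitem{SV} B.~Sudakov and J.~Verstra\"ete, \emph{Cycle lengths in sparse graphs}, Combinatorica \textbf{28} (2008), 357--372.

\bibitem{Tropp} J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Voss} H.-J. Voss, \emph{Cycles and bridges in graphs}, Kluwer, Dordrecht, 1991.

\end{thebibliography}

\end{document}
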